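\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}
\newcommand{\head}[1]{\vskip 3mm\noindent{\bf #1}}

\begin{document}

\title[The Muskat Problem on the Half-plane in $C^1$]
{The 2D Muskat Problem on the Half-plane: \\ Well-posedness in $C^1$ and $C^{1,1}$, \\ and Ill-posedness in Between}
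\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Muskat problem on the half-plane is locally well-posed for interfaces with bounded and uniformly continuous slopes. The slope may be arbitrarily large, and the interface may touch the impermeable bottom on any closed set and grow almost linearly at $\pm\infty$. This lowers the $H^3$ regularity required in a theorem of Zlato\v s to the critical level known on the whole plane. We also determine which H\"older regularity of the slope persists. The space $C^{1,1}$ is preserved for a positive time, while the problem is ill-posed in $C^{1,\alpha}$ for all $\alpha\in(0,1)$, as well as in $H^\sigma$ for all $\sigma\in(\frac32,\frac52]$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{S1}

The {\it Muskat problem} describes two incompressible immiscible fluids with densities $\varrho_1>\varrho_0$ (and, here, equal viscosities) that move through a porous medium according to Darcy's law. We study it on the half-plane $\R\times\R^+$, whose boundary is an impermeable bottom, with the heavier fluid occupying the region under the graph of a function $f(\cdot,t)\ge0$. With the normalization $\varrho_1-\varrho_0=2\pi$, this function solves
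\begin{equation}\label{1.1}
f_t(x,t)=PV\int_\R\sum_\pm\frac{y\,(f_x(x,t)\pm f_x(x-y,t))}{y^2+(f(x,t)\pm f(x-y,t))^2}\,dy
\end{equation}
(see \cite[Section 2]{Z1}). The equation is invariant under $f\mapsto r^{-1}f(rx,rt)$, so $C^1$ is a critical space for it.

On the whole plane only the term with the minus signs is present, and the local theory is well developed. After the $H^3$ result of C\'ordoba and Gancedo \cite{CG}, large data well-posedness was proved in subcritical Sobolev spaces, including $H^\sigma$ for all $\sigma>\frac32$ \cite{CGSV,Mat,AM}. It was then obtained in the critical spaces $H^{3/2}$ \cite{AN}, $C^1\cap L^2$ \cite{CNX}, and $B^{1+1/p}_{p,1}$ \cite{AMW}.

Much less is known when the interface touches the bottom, because the parabolicity of \eqref{1.1} degenerates where $f$ vanishes. Zlato\v s \cite[Theorem 1.1]{Z1} proved local well-posedness for data $\psi\ge0$ whose derivative is uniformly locally in $H^2$ and which satisfy $|\psi(x)-\psi(z)|\le C|x-z|^{1-\gamma}$ for $|x-z|\ge1$, with some $\gamma>0$. In \cite{Z2} he showed that even small solutions can leave this class in finite time. He also remarked in \cite{Z1} that a low regularity theory should be considerably harder than on the plane, and we are not aware of one in the literature. Related works treat analytic thin layers between two fluids \cite{CZ}, acute corners in weighted H\"older spaces \cite{Vas}, and contact points with surface tension \cite{BCG}.

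We provide such a theory here. It shows that \eqref{1.1} is locally well-posed in $C^{1,\alpha}$, with $\alpha\in[0,1]$, {\it precisely when $\alpha=0$ or $\alpha=1$}. By this we mean existence, uniqueness, and persistence of regularity, with $C^{1,0}$ standing for uniformly continuous slopes.

\head{Basic setup.}
We write \eqref{1.1} in the divergence form
\begin{equation}\label{1.2}
f_t=\partial_xQ[f],\qquad Q[f](x):=PV\int_\R\sum_\pm\arctan\frac{f(x)\pm f(x-y)}y\,dy.
\end{equation}
For $g:\R\to\R$ and $\rho>0$ let
\[
[g]:=\sup_{x\in\R}\int_{|y|\ge1}\frac{|g(x)-g(x-y)|}{y^2}\,dy
\qquad\text{and}\qquad
\osc_\rho g:=\sup_{|x-z|\le\rho}|g(x)-g(z)|.
\]
Let $X$ be the set of all $\psi\ge0$ such that $\psi'$ is bounded and uniformly continuous and $[\psi]<\infty$. Let $BUC^1$ be the space of bounded functions with bounded and uniformly continuous derivatives. A {\it solution} on $[0,T]$ with initial datum $\psi\in X$ is a function $f\ge0$ that satisfies \eqref{1.2} in the sense of distributions, with
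\[
f-\psi\in C([0,T];BUC^1)\qquad\text{and}\qquad f(\cdot,0)=\psi.
\]

\head{Main results.}
The first one is local well-posedness in $X$, with a blow-up criterion.

\begin{theorem}\label{T1}
For each $\psi\in X$ there are a maximal time $T_\psi\in(0,\infty]$ and a solution $f$ on $[0,T_\psi)$ with initial datum $\psi$, and the following hold.

(i) For each $T<T_\psi$, $f$ is the unique solution on $[0,T]$. There is $C_T$ such that on the set $\{f>0,\ 0<t\le T\}$ we have $|f_{xx}|\le C_T(t^{-1}+f^{-1})$, and \eqref{1.1} holds there pointwise.

(ii) For each $M\ge1$ there is $\eps_M>0$ such that if $\|\psi'\|_{L^\infty}\le M$, $[\psi]\le B$, and $\osc_\rho\psi'\le\eps_M$, then $T_\psi$ has a positive lower bound depending only on $M,B,\rho$. If $T_\psi<\infty$ and $|f_x|\le M$ on $\R\times[0,T_\psi)$, then
\[
\liminf_{t\to T_\psi}\ \osc_\rho f_x(\cdot,t)\ge\eps_M\qquad\text{for all }\rho>0.
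\]

(iii) Let $f_n$ be the solutions with initial data $\psi_n\in X$, where $\|\psi_n-\psi\|_{W^{1,\infty}}\to0$. Then for some $T>0$ we have $(f_n,\partial_xf_n)\to(f,f_x)$ locally uniformly on $\R\times[0,T]$. The convergence is uniform if $\psi$ is bounded.
\end{theorem}

{\it Remarks.}
1. All data from \cite[Theorem 1.1]{Z1} belong to $X$, and by (i) the solutions found there coincide with ours. We assume nothing about the set $\{\psi=0\}$ or about the order of vanishing of $\psi$.
\smallskip

2. The condition $[\psi]<\infty$ also allows faster growth than \cite{Z1} does, for instance $|x|\ln^{-2}|x|$. A similar Dini condition was used on the whole space by Cameron \cite{Cam}.
\smallskip

The next two results describe which additional regularity is propagated.

\begin{theorem}\label{T2}
For each $M\ge1$ there is $c_M>0$ such that if $\psi\in X$, $\|\psi'\|_{L^\infty}\le M$, and $\|\psi''\|_{L^\infty}\le\mu$ for some $\mu\in(0,\infty)$, then $T_\psi>c_M\mu^{-1}$ and $|f_{xx}|\le2\mu$ on $\R\times[0,c_M\mu^{-1}]$.
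\end{theorem}

\begin{theorem}\label{T3}
Let $Y=C^{1,\alpha}(\R)$ with $\alpha\in(0,1)$, or $Y=H^\sigma(\R)$ with $\sigma\in(\frac32,\frac52]$. There are compactly supported $0\le\psi\in Y$ with arbitrarily small norms for which \eqref{1.2} has no non-negative distributional solution in $L^\infty([0,T];Y)$ with initial datum $\psi$, for any $T>0$.
\end{theorem}

{\it Remarks.}
1. The data in Theorem \ref{T3} belong to $X$. They therefore have unique solutions, which leave every bounded subset of $Y$ instantly. This is an effect of the bottom, since all these Sobolev spaces are spaces of well-posedness on the plane.
\smallskip

2. We do not treat interfaces with corners, the space $H^{3/2}$, or horizontal strips.

\head{Discussion of the proofs and organization of the paper.}
For a thin layer we have $Q[f]\approx2\pi ff_x$. So near the bottom \eqref{1.2} resembles the porous medium equation, perturbed by a non-local drift. Theorems \ref{T2} and \ref{T3} reflect the fact that quadratic vanishing is the threshold for waiting times in that equation \cite{Vaz}. But moving porous medium fronts have corners, so persistence of $C^1$ regularity must be due to the non-local terms. The same terms make the kernel of the linearized equation change sign at arbitrarily small distances, and this is the main obstacle to uniqueness.

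In Section \ref{S2} we lift the data by $\eta$ and add viscosity $\eta^2$. Section \ref{S3} contains a slope inequality. It is a small slope version of the one behind the maximum principle in \cite[Theorem 1.2(ii)]{Z2}, and we give a short proof that identifies the case of equality. In Section \ref{S4} we combine it with the idea from \cite{CNX} of applying the maximum principle to the difference of $f_x$ and a smooth function. Section \ref{S5} bounds $f_{xx}$, partly via a nonlinear lower bound in the spirit of \cite{CV,CGSV}. In Section \ref{S6} the case of equality is used to exclude corners on the bottom.

The key estimate is in Section \ref{S7}. A primitive $G$ of a solution to the linearized equation solves the same linear equation as $f$ does. Convexity of $G^2f^{-1/2}$ then produces a Hardy-type dissipation, which absorbs the negative part of the kernel. In Section \ref{S8} this linear estimate yields uniqueness via the error formula for semigroups, familiar from conservation laws \cite{Bre}, and we finish the proofs of Theorems \ref{T1} and \ref{T2}. Theorem \ref{T3} is proved in Section \ref{S9}.

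\section{Basic Bounds and the Approximating Equations}\label{S2}

Fix $M,B\ge1$ and a modulus of continuity $\omega$. Let $\cK$ be the set of all $\psi\in X$ with $\|\psi'\|_{L^\infty}\le M$, $[\psi]\le B$, and $\osc_\rho\psi'\le\omega(\rho)$ for all $\rho>0$. All interfaces below satisfy $|f_x|\le M+1$. Unless we say otherwise, constants $C,c>0$ and those in $O(\cdot)$ depend only on $M$. Integrals are principal values when needed, and we often drop $t$ from the notation. We fix a smooth mollifier $\phi\ge0$ supported in $[-1,1]$ and let $\phi_\delta:=\delta^{-1}\phi(\cdot/\delta)$.

We write $p:=f_x$ and $q:=f_{xx}$, evaluated at $x$ when no argument is shown. For $x,z\in\R$ let
\begin{gather*}
y:=x-z,\qquad h:=f(x),\qquad s:=f(z),\qquad w:=1+ip(x),\\
a_\pm:=\frac{h\pm s}y,\qquad \Delta:=a_-,\qquad Z_\pm:=y(1+ia_\pm).
\end{gather*}
With $\kappa(y,\tau):=y(y^2+\tau^2)^{-1}=\Re(y+i\tau)^{-1}$, let also
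\[
K_\pm:=\kappa(y,h\pm s),\quad K:=K_--K_+,\quad k(x,z):=\partial_zK,\quad b_\pm(x):=\int K_\pm\,dz,\quad b:=b_++b_-.
\]
The kernels $K_\pm$ are antisymmetric in $(x,z)$. Since $\kappa$ is even in $\tau$ and $|\nabla^j\kappa|\le C_j|y|^{-1-j}$,
\begin{equation}\label{2.1}
|yK|+|y^2k|\le C\min\{1,h|y|^{-1}\}.
\end{equation}
Subtracting an odd function of $y$ from the integrand in \eqref{1.2} gives
\begin{equation}\label{2.2}
Q[f](x)=\int_\R\int_0^{2h}\big[\kappa(y,\tau+s-h)-\kappa(y,\tau)\big]\,d\tau dy.
\end{equation}
The inside integral is bounded by $\min\{2\pi,2h|s-h|y^{-2}\}$, so $Q[f]$ is well defined when $[f]<\infty$. Moreover, $Q[f_n]\to Q[f]$ in $L^1_{\rm loc}$ if $f_n-f$ are uniformly bounded and converge to 0 pointwise.

\begin{lemma}\label{L2.1}
Let $\delta\in(0,\frac12]$, $|x-x'|\le\delta$, and $\|f-\tilde f\|_{L^\infty}\le\delta$. Then
\begin{align*}
|Q[f](x)-Q[f](x')|&\le C(1+[f])\,\delta|\ln\delta|,\\
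|Q[f](x)-Q[\tilde f](x)|&\le C(1+[f])\,\delta|\ln\delta|\ln(2+f(x)).
\end{align*}
\end{lemma}

\begin{proof}
Let $Q^\delta$ be the part of $Q$ with $|y|\ge\delta$, so that $|Q-Q^\delta|\le2\pi\delta$. Its derivative in a direction $g$ is
\begin{equation}\label{2.3}
g(x)\int_{|y|\ge\delta}(K_++K_-)\,dz-\int_{|y|\ge\delta}Kg(z)\,dz.
\end{equation}
From $|K_\pm-\kappa(y,h\pm h)|\le|s-h|y^{-2}$ we get
\begin{equation}\label{2.4}
\bigg|\int_{|y|\ge1}K_\pm\,dz\bigg|\le[f].
\end{equation}
This and \eqref{2.1} give the second claim. For the first, note that $\partial_xQ^\delta$ is \eqref{2.3} with $g=p$, and that $\int_{|y|\ge1}Kp(z)\,dz=O(1)-\int_{|y|\ge1}k\,(s-h)\,dz$ by integration by parts.
\end{proof}

We will approximate \eqref{1.2} by
\begin{equation}\label{2.5}
f_t=\partial_xQ[f]+\nu f_{xx}.
\end{equation}
If $f$ solves \eqref{2.5} with $\nu\in[0,1]$ and initial datum $\psi$, and $[f]$ is locally bounded in time, then Lemma \ref{L2.1} yields $\|\phi_\delta*f_t\|_{L^\infty}\le C(1+[f])\delta^{-1}$. We also have $\|f-\phi_\delta*f\|_{L^\infty}\le C\delta$ and $[f]\le[\psi]+4\|f-\psi\|_{L^\infty}$. Gr\"onwall's inequality and optimization in $\delta$ now give, for $0\le t'<t$,
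\begin{equation}\label{2.6}
[f(\cdot,t)]+\frac{\|f(\cdot,t)-f(\cdot,t')\|_{L^\infty}}{\sqrt{t-t'}}\le C(1+[\psi])e^{Ct}.
\end{equation}
In particular, any distributional solution to \eqref{1.2} that stays in $\cK$ is a solution in the sense of Section \ref{S1}.

\head{The viscous flow.}
For $\eta\in(0,\frac12]$ let
\[
\nu:=\eta^2\qquad\text{and}\qquad\cK_\eta:=\{\phi_\eta*\psi+\eta\,|\,\psi\in\cK\}\subseteq\cK.
\]
If $\psi\in\cK_\eta$, then $f\mapsto\partial_xQ[f]$ is a smooth map from $\{f\in\psi+C^{1,1/2}\,|\,\inf f>0\}$ to the bounded continuous functions. For the part with $|y|\le1$ this is clear from \eqref{1.1}. For $\partial_xQ^1$ it holds even in the $C^1$ topology, by the formulas in the last proof, because each derivative in $h$ or $s$ gains a factor $|y|^{-1}$. Splitting the integral at $|y|=R^{-2}$ and $|y|=1$ also shows that
\begin{equation}\label{2.7}
\|\partial_xQ[f]\|_{L^\infty}\le C(1+[f])\ln R,\qquad R:=2+\|p\|_{C^{1/2}}+(\inf f)^{-1}.
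\end{equation}
The operator $e^{\nu t\partial_x^2}$ maps $L^\infty$ to $C^{1,1/2}$ with norm at most $C(1+(\nu t)^{-3/4})$. So the contraction mapping theorem gives a local semiflow $S^\eta_t$ for \eqref{2.5}, which is smooth in the initial datum and continues while $R$ stays bounded. It commutes with translations. Differentiating with respect to them shows that for $\psi\in\cK_\eta$, all derivatives of $f:=S^\eta_t\psi$ are bounded on compact time intervals. In the same way, the linearized flow preserves boundedness of a function and all its derivatives.

Let $\cD:=\partial_t-b\,\partial_x-\nu\partial_x^2$. Since $\int\sum_\pm\partial_z\arctan a_\pm\,dz=\pi$, the right-hand side of \eqref{1.1} equals $\pi+\int\sum_\pm\Im(wZ_\pm^{-1})\,dz$ (this form is from \cite{Z1}). Differentiation in $x$ at fixed $z$ yields
\begin{align}
\cD f&=\pi+\int\sum_\pm\Im Z_\pm^{-1}\,dz,\label{2.8}\\
\cD p&=\int\Sigma(y,s)\,dz,&\Sigma(y,s)&:=-\sum_\pm\Im\big(w^2Z_\pm^{-2}\big),\label{2.9}\\
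\cD q&=\int\Gamma(y,s)\,dz,&\Gamma(y,s)&:=\sum_\pm\Im\big(2w^3Z_\pm^{-3}-3iqwZ_\pm^{-2}\big).\label{2.10}
\end{align}
We regard $h,p,q$ as parameters of $\Sigma$ and $\Gamma$, and denote their summands by $\Sigma_\pm$ and $\Gamma_\pm$.

In maximum principle arguments we will assume that spatial extrema are attained. In general one takes an extremizing sequence $x_n$ along which $f(x_n+\cdot)-f(x_n)$ (and any comparison function) converges in $C^\infty_{\rm loc}$ and $f(x_n)\to h\in(0,\infty]$. The part of $b$ with $|y|\ge1$ obeys \eqref{2.4}, and all other integrals used converge by dominated convergence, with the $+$ terms disappearing if $h=\infty$. The estimates then apply to the limit.

\begin{lemma}\label{L2.2}
Let $\psi\in\cK_\eta$ and $T_0<\infty$. As long as $t\le T_0$ and $|p|\le M+1$, the solution $f=S^\eta_t\psi$ continues to exist and satisfies $f\ge\eta$ and $\|p\|_{C^{1/2}}\le C(M,B,T_0)\,\eta^{-2}$.
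\end{lemma}

\begin{proof}
At a minimum of $f$ we have $d:=s-h\ge0$. The integrand in \eqref{2.8} is then
\[
\frac d{y^2+d^2}-\frac{2h+d}{y^2+(2h+d)^2}\ge-\frac{2h}{y^2+4h^2},
\]
so $\cD f\ge0$ there, and $f\ge\eta$. Duhamel's formula, \eqref{2.6}, and \eqref{2.7} now give $\sup_tR\le C(M,B,T_0)\,\eta^{-3/2}\ln\sup_tR$, which proves the rest.
\end{proof}

\section{A Slope Inequality}\label{S3}

There is an absolute constant $c_0\in(0,1)$ such that for $n\in\{3,4\}$ and $|p|+|a_-|\le c_0\min\{1,|a_+|\}$,
\begin{equation}\label{3.1}
\Re\Big(w^{n-1}\big[(1+ia_-)^{-n}-(1+ia_+)^{-n}\big]\Big)\ge\tfrac14\min\{1,a_+^2\}.
\end{equation}
Indeed, the square bracket has real part at least $1-Ca_-^2-(1+a_+^2)^{-1}$ and modulus at most $C\min\{1,|a_+|\}$. We will apply this to
\begin{equation}\label{3.2}
\partial_s\Sigma=-2y^{-3}\Re\Big(w^2\big[(1+ia_-)^{-3}-(1+ia_+)^{-3}\big]\Big).
\end{equation}
Also, on the tangent line $s=h-py$ we have $Z_-=wy$ and $Z_+=\bar wy+2ih$, so for $h>0$
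\begin{equation}\label{3.3}
\int_\R\Sigma(y,h-py)\,dy=0.
\end{equation}

\begin{lemma}\label{L3.1}
There is $\theta_0>0$ such that the following holds. Let $p=\theta\in(0,\theta_0]$, let $F\ge0$ satisfy $F(0)=h>0$ and $|F'|\le\theta$ on $\R$, and let $D(y):=\Sigma(y,F(y))-\Sigma(y,h-\theta y)$. Then $D\le0$ on $[-h,h]$ and
\[
\cS(F,\theta):=\int_{|y|\ge h}D(y)\,dy\le0,
\]
with equality only if $F(y)\equiv|h-\theta y|$.
\end{lemma}

\begin{proof}
By scaling we can take $h=\theta$. Since $F(y)-\theta(1-y)$ has the sign of $y$, \eqref{3.1} and \eqref{3.2} show that $D\le0$ for $|y|\le\frac{c_0}2$. When $|y|\ge\frac{c_0}2$ and $|s|\le\theta(1+|y|)$, we have $a_\pm=O(\theta)$ and therefore
\begin{equation}\label{3.4}
\partial_s^2\Sigma=6\sum_\pm\Im\big(w^2Z_\pm^{-4}\big)=24\theta\big(m(y)+O(\theta^2y^{-4})\big),\qquad m(y):=\frac{y-2}{y^5}.
\end{equation}
As $\Sigma$ is even in $s$, for these $s\ge0$ it is strictly increasing in $s$ when $y\le-\frac{c_0}2$, and strictly decreasing when $\frac{c_0}2\le y\le1$. So for all $y\le1$ we have $D(y)\le0$, with equality only if $F(y)=\theta(1-y)$.

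For $y\ge1$ write $F=\theta(y-1+E)$. Then $E$ is non-increasing and $1-y\le E\le2$. Let
\[
P(y):=\frac1{12\theta^2}\int_y^\infty\partial_s\Sigma(y',\theta(y'-1))\,dy'.
\]
On the line $s=\theta(y-1)$ we have $Z_+=wy$ and $Z_-=\bar w(y-1)+w$. Hence
\[
\int_1^\infty w^2(Z_-^{-3}-Z_+^{-3})\,dy=\frac1{2\bar w}-\frac1{2w}
\]
is imaginary, and so $P(1)=0$. By \eqref{3.4}, $P'=-2(y-1)(m+O(\theta^2y^{-4}))$. Integrating this from 1 when $y\le2$, and from $\infty$ when $y\ge2$, gives $P=(1+O(\theta^2))(y-1)^2y^{-4}$. Taylor's formula shows that $D=12\theta^3[-EP'+E^2(m+O(\theta^2y^{-4}))]$. After integration by parts, with $\tilde m:=m+\frac18y^{-4}$,
\[
\frac1{12\theta^3}\int_1^\infty D\,dy\le-\frac34\int_1^\infty|E'|\frac{(y-1)^2}{y^4}\,dy+\int_1^\infty E^2\tilde m\,dy-\frac1{16}\int_1^\infty\frac{E^2}{y^4}\,dy.
\]
Let $W(y):=\int_y^\infty\tilde m=(\frac38y-\frac12)y^{-4}\le\frac38(y-1)y^{-4}$. The function $\tilde m$ is first negative and then positive, $W(1)<0$, and $E_+$ is non-increasing. Thus $\int_1^\infty E_+^2\tilde m\,dy\le0$. From $E_-\le y-1$ we also get
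\[
\int_1^\infty E_-^2\tilde m\,dy=\int_1^\infty2E_-E_-'W\,dy\le\frac34\int_1^\infty|E'|\frac{(y-1)^2}{y^4}\,dy.
\]
So $\int_1^\infty D\,dy\le0$, with equality only if $E\equiv0$. Finally, if $F=|h-\theta y|$ for $|y|\ge h$, then $|F'|\le\theta$ forces this on $[-h,h]$ as well.
\end{proof}

\section{A Priori Estimates on $f_x$}\label{S4}

From now on $\eps\in(0,\eps_M]$, where $\eps_M$ will be decreased finitely many times, and $\rho\in(0,1]$ is such that $\omega(\rho)\le\eps$. Constants $C_*$ depend only on $M,B,\eps,\rho$.

\begin{proposition}\label{P4.1}
There are $\lambda,T\in(0,1]$, depending only on $M,B,\eps,\rho$, such that for each $\eta$ and $\psi\in\cK_\eta$, the solution $f=S^\eta_t\psi$ exists on $[0,T]$. Moreover, there is a function $p_0(x)$ with $\|p_0\|_{C^3}\le C_*$ such that on $[0,T]$ we have
\begin{gather}
u:=p-p_0\in[-7\eps,7\eps],\qquad\osc_{2\lambda}p\le15\eps,\label{4.1}\\
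p_0=0\ \text{ and }\ |p|\le7\eps\ \text{ on }[x-2\lambda,x+2\lambda]\ \text{ whenever }f(x)\le\lambda\eps^{-1}.\label{4.2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth function that vanishes on $[-4\eps,4\eps]$ and satisfies $|\chi(r)-r|\le5\eps$, and let $p_0:=\chi(\phi_\rho*\psi')$. Then $|\psi'-p_0|\le6\eps$. Since $\psi\ge0$ forces $|\psi'|\le\rho^{-1}\psi+\eps$, we have $p_0=0$ wherever $\psi\le2\eps\rho$. Choose $\lambda$ so that $2\lambda\|p_0'\|_{L^\infty}\le\eps$ and $\lambda(\eps^{-1}+1+2M)\le2\eps\rho$. Then \eqref{4.1} and \eqref{4.2} hold while $|u|\le7\eps$ and $|f-\psi|\le\lambda$. In view of \eqref{2.6} and Lemma \ref{L2.2}, it suffices to show that during this time, $u_t\le C_*$ at any $x$ with $u(x)=\|u\|_{L^\infty}>0$. (Negative extrema are handled by reflection in $x$.) At such a point, $p_x=p_0'$ and $\nu p_{xx}\le C_*$.

If $h\le\lambda\eps^{-1}$, then $p_x(x)=0$ and $|p|\le p(x)\le7\eps$ on $[x-\lambda,x+\lambda]$. Continuing $f$ by constants outside this interval changes the integral in \eqref{2.9} by at most $C\lambda^{-1}$. So \eqref{3.3} and Lemma \ref{L3.1} give $u_t\le C_*$.

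If $h>\lambda\eps^{-1}$, then the $+$ terms and the region $|y|\ge\lambda$ contribute at most $C_*$ to $bp_0'+\int\Sigma\,dz$. What remains is $\int_{|y|\le\lambda}y^{-2}H(y,\Delta)\,dy$, where
\[
H(y,a):=\frac{y\,p_0'(x)}{1+a^2}-\Im\frac{w^2}{(1+ia)^2}.
\]
For $|y|\le\lambda$ and $|a-p|\le15\eps$ we have $\partial_aH=2(1+p^2)^{-1}+O(\eps)>0$. Since $u$ is maximal at $x$,
\[
\Delta\le\tilde\Delta(y):=p(x)+\int_0^1\big(p_0(x-ry)-p_0(x)\big)\,dr,
\]
and so $H(y,\Delta)\le H(y,\tilde\Delta(y))$. The last function vanishes at $y=0$ and has $C^2$ norm at most $C_*$. Hence the principal value integral is at most $C_*$.
\end{proof}

\section{A Priori Estimates on $f_{xx}$}\label{S5}

In this section $f=S^\eta_t\psi$ with $\psi\in\cK_\eta$. We will use that
\begin{equation}\label{5.1}
\partial_s\Gamma_\pm=\mp6\Re\big(w^3Z_\pm^{-4}\big)\mp6q\Im\big(wZ_\pm^{-3}\big).
\end{equation}
The absolute constant $c_1\in(0,1)$ below is fixed in the proof of Lemma \ref{L5.3}.

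\begin{lemma}\label{L5.1}
Assume that $\mu:=|q(x)|\ge c_1h^{-1}$. Let $\Pi$ agree with $f$ to third order at $x$, and assume that on $[x-\mu^{-1},x+\mu^{-1}]$ we have $|q|\le\sgn(q(x))\,\Pi''$ and $|\Pi^{(j)}|\le C\mu^{j-1}$ for $j=2,3,4$. Then
\[
\sgn(q(x))\,\cD q(x)\le C\mu^2-c\int_{|y|\le c/\mu}\frac{|\Pi(z)-f(z)|}{y^4}\,dz.
\]
\end{lemma}

\begin{proof}
By scaling we can take $\mu=1$. Since $|Z_+|^2\ge y^2+c_1^2$, the term $\Gamma_+$ contributes $O(1)$ to \eqref{2.10}, and so does the region $|y|\ge c$. If $c$ is small, $|y|\le c$, and $s$ is between $f(z)$ and $\Pi(z)$, then \eqref{5.1} gives $y^4\partial_s\Gamma_-=6(1+p^2)^{-1}+O(y)\ge c$. As $\Pi-f$ has the sign of $q(x)$, it remains to bound $\int_{|y|\le c}\Gamma_-(y,\Pi(z))\,dz$. With $a:=(\Pi(x)-\Pi(z))/y$, this integrand equals $\partial_x^3\arctan a-\Pi'''(x)\,y^{-1}(1+a^2)^{-1}$, so its principal value integral is $O(1)$.
\end{proof}

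\begin{lemma}\label{L5.2}
In the setting of Proposition \ref{P4.1} we have $|q|\le\Lambda W$ on $\R\times(0,T]$, where $W:=t^{-1}+f^{-1}$ and $\Lambda:=2(M+1)\lambda^{-1}$.
\end{lemma}

\begin{proof}
Otherwise consider the first time and a point $x$ at which $\mu:=|q(x)|=\Lambda W(x)$. There we have $\cD(|q|-\Lambda W)\ge0$, as well as $\mu^{-1}\le\min\{\lambda,\frac h{2(M+1)}\}$. So for $|y|\le\mu^{-1}$ we have $\frac h2\le s\le2h$ and $\frac\mu2\le\Lambda W(z)\le2\mu$. Lemma \ref{L5.1} therefore applies with $\Pi''=\sgn(q(x))\Lambda W$. By \eqref{4.1}, $|\Pi(z)-f(z)|\ge\frac14\mu y^2-15\eps|y|\ge\frac18\mu y^2$ when $120\eps\le\mu|y|\le1$. Hence
\[
\cD|q|\le(C-c\eps^{-1})\mu^2.
\]
On the other hand, splitting the integral in \eqref{2.8} at $|y|=\mu^{-1}$ and $|y|=h$ gives $|\cD f|\le C\ln(2\mu h)\le C\mu h$. Since also $\nu\le h$,
\[
-\Lambda\cD W=\Lambda\big(t^{-2}+h^{-2}\cD f+2\nu p^2h^{-3}\big)\le C\mu^2.
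\]
This is a contradiction when $\eps_M$ is small enough.
\end{proof}

\begin{lemma}\label{L5.3}
While $|p|\le M+1$, we have $\frac d{dt}\|q\|_{L^\infty}\le C\|q\|_{L^\infty}^2$. If also $\|p\|_{L^\infty}\ge1$, then $\frac d{dt}\|p\|_{L^\infty}\le C\|q\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Let $\mu:=\|q\|_{L^\infty}=|q(x)|$ and $\Pi(z):=h-py+\frac12qy^2$. We need to show that $\sgn(q)\int\Gamma\,dz\le C\mu^2$. This follows from Lemma \ref{L5.1} if $\mu h\ge c_1$, so assume that $\theta^2:=\mu h<c_1$. Note that $f\ge0$ implies $p^2\le2\mu h$.

Rescale so that $h=\mu=\theta$, and let $c_2$ be a small absolute constant. If $|y|\le c_2$ and $s$ is between $f(z)$ and $\Pi(z)$, then $|p|+|a_-|\le4\theta$ and $|a_+|\ge\theta/c_2$. So \eqref{3.1} and \eqref{5.1} give
\[
y^4\partial_s\Gamma\ge\tfrac32\min\{1,a_+^2\}-C\theta\min\{1,|a_+|\}\ge0
\]
when $c_1,c_2$ are small. Thus $\sgn(q)[\Gamma(y,f(z))-\Gamma(y,\Pi(z))]\le0$ for $|y|\le c_2$. Next, $\Gamma$ is even in $s$ and vanishes identically when $h=p=q=0$. For $|y|\ge c_2$ and all $s\in\R$ we therefore have $|\Gamma|\le C\theta y^{-2}$ and $|\partial_s^2\Gamma|\le C\theta y^{-4}$. Since $|f(z)|+|\Pi(z)|\le C\theta y^2$ there,
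\[
\int_{|y|\ge c_2}|\Gamma(y,f(z))-\Gamma(y,\Pi(z))|\,dz\le C\theta\int_\R\min\{y^{-2},\theta^2\}\,dy\le C\mu^2.
\]

It remains to show that $|\int_\R\Gamma(y,\Pi(z))\,dz|\le C\mu^2$. Now rescale so that $\mu=1$, which makes $h$ and $p$ small. The integral of $\Gamma_-$ is $O(1)$ as in Lemma \ref{L5.1}. The polynomial $Z_+=y+i(2h-py+\frac12qy^2)$ has one root in the lower half-plane near 0, and one near $2i/q$. Shifting the contour to $\R+i$ shows that $\int_\R Z_+^{-n}dy=O(1)$ for $n=2,3$. This proves the first claim.

For the second, let $p(x)=\|p\|_{L^\infty}\ge1$ (after a reflection). Then $h\ge\frac1{2\mu}$, so $\Sigma_+$ and the region $|y|\ge\mu^{-1}$ contribute at most $C\mu$ to \eqref{2.9}. For $|y|\le\mu^{-1}$ we have $0\le\Delta\le p$, and so $\Sigma_-=-2(p-\Delta)(1+p\Delta)y^{-2}(1+\Delta^2)^{-2}\le0$.
\end{proof}

\section{Continuity of the Slope at the Bottom}\label{S6}

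\begin{proposition}\label{P6.1}
Let $\theta(\delta)$ be the supremum of $|p(x,t)|$ over all solutions from Proposition \ref{P4.1} (with all $\eta$ and $\psi\in\cK_\eta$) and all $(x,t)\in\R\times[0,T]$ with $f(x,t)\le\delta$. Then $\lim_{\delta\to0}\theta(\delta)=0$.
\end{proposition}

\begin{proof}
Assume that the limit is $\theta>0$; by \eqref{4.2}, $\theta\le7\eps$. After reflections, there are solutions $f_n$ and points $(x_n,t_n)$ with $h_n:=f_n(x_n,t_n)\to0$ and $\partial_xf_n(x_n,t_n)\to\theta$. Proposition \ref{P4.1} with $\frac\theta8$ in place of $\eps$ shows that $\liminf t_n>0$. In this proof, $C$ may also depend on $\Lambda$.

We first rescale in a moving frame. Let
\[
c[g]:=2\int_{|z|\ge1}\kappa(-z,g(z))\,dz\qquad\text{and}\qquad\tilde Q[g]:=Q[g]-c[g]\,g.
\]
For $t\in[-1,0]$ let $g_n(x,t):=h_n^{-1}f_n(x_n+h_n(x+X_n(t)),t_n+h_nt)$, where $X_n$ solves the ODE $X_n'=-c[g_n]$ with $X_n(0)=0$. Then $g_n(0,0)=1$ and
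\[
\partial_tg_n=\partial_x\tilde Q[g_n]+\nu_n\partial_x^2g_n,\qquad\nu_n:=\eta_n^2h_n^{-1}\le h_n.
\]
For $|z|\ge2|x|+1$, the integrand of $\tilde Q[g](x)$ is
\[
\int_{-g(x)}^{g(x)}\big[\kappa(x-z,g(z)+r)-\kappa(-z,g(z))\big]dr=O\big(g(x)(|x|+g(x))z^{-2}\big).
\]
Hence $|\tilde Q[g_n](x)|\le C(1+|x|+g_n(0))^2$. Testing the equation with mollifiers and using \eqref{4.2}, we find $\tau>0$ such that $\frac12\le g_n\le2$ on $[-2,2]\times[-\tau,0]$ for large $n$. We also find that a subsequence converges locally uniformly on $\R\times[-\tau,0]$ to a distributional solution $g$ of $g_t=\partial_x\tilde Q[g]$. Lemma \ref{L5.2} gives $|\partial_x^2g_n|\le C$ on $[-2,2]\times[-\tau,0]$, so the drift $b-c[g_n]$ in the equation \eqref{2.9} for $g_n$ is bounded by $C$ on $[-1,1]\times[-\tau,0]$.

Let $R_n:=h_n^{-1/2}$, and let $\theta_n$ be the maximum of $|\partial_xg_n|$ on $[-R_n,R_n]\times[-\tau,0]$. By the definition of $\theta$ we have $\theta_n\to\theta$. Fix a small $\sigma>0$ and let
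\[
d_n(t):=\min_{|x|\le1}\big[\theta_n-\partial_xg_n(x,t)+\sigma x^2\big]\ge0,
\]
so that $d_n(0)\to0$. Consider a time with $d_n(t)<\sigma$ and a minimum point $x$, and let $p,h,\Delta$ refer to $g_n$. Then $x$ is also a minimum point on $[-R_n,R_n]$. Hence $|p_x|\le2\sigma$, $p_{xx}\le2\sigma$, and $\Delta\le\tilde\Delta:=p-\sigma xy+\frac\sigma3y^2$ for $|y|\le2$. By \eqref{2.9} and \eqref{3.3},
\[
p_t\le C\sigma+\int\big[\Sigma(y,h-\Delta y)-\Sigma(y,h-py)\big]\,dy.
\]
For $|y|\le h$ the integrand is increasing in $\Delta$, by \eqref{3.1} and \eqref{3.2}. When we replace $\Delta$ by $\tilde\Delta$, it becomes a multiple of $y^{-1}$ plus $O(\sigma)$, so this region contributes at most $C\sigma$. For $|y|\ge h$ we replace the parameter $p$ by $\theta_n$, at a cost of $C(\theta_n-p)\le C\sigma$. We also continue $g_n$ by constants outside $[-R_n,R_n]$, at a cost of $CR_n^{-1}$. With $F_n:=g_n(x-\cdot,t)$ after this modification, Lemma \ref{L3.1} yields
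\[
d_n'(t)\ge|\cS(F_n,\theta_n)|-C\sigma-CR_n^{-1}
\]
for almost all such $t$. Decrease $\tau$ so that $C\tau\le\frac12$. Integrating backward from $t=0$, we see that for large $n$ we have $d_n<\sigma$ on $[-\tau,0]$ and $\int_{-\tau}^0|\cS(F_n,\theta_n)|\,dt\le\sigma$. Fatou's lemma now gives
\[
\int_{-\tau}^0\min_{|x|\le1}|\cS(g(x-\cdot,t),\theta)|\,dt\le\sigma.
\]
Since $\sigma$ was arbitrary, Lemma \ref{L3.1} and continuity of $g$ show that $g(x,t)=\theta|x-\xi(t)|$ for some continuous $\xi$ and all $t\in[-\tau,0]$.

Such $g$ cannot be a solution. Indeed, $Q[\theta|\cdot|]$ is odd, and for $x>0$ it equals
\[
\int_\R\Big[\arctan\theta+\arctan\Big(\frac{2\theta x}y-\theta\Big)\Big]dy=\int_0^{2\theta x}\int_\R\kappa(y,r-\theta y)\,dydr=c_\theta x,\qquad c_\theta:=\frac{2\pi\theta^2}{1+\theta^2}.
\]
So $g_t=c_\theta-c[g]g_x$, and for large $R$ the function $g(R,t)+g(-R,t)=2\theta R$ has time derivative $2c_\theta>0$. This is a contradiction.
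\end{proof}

\section{Estimates on the Linearized Equation}\label{S7}

Let $f,u,\lambda,T$ be from Proposition \ref{P4.1}. By \eqref{2.3}, the linearization of \eqref{2.5} at $f$ is $g_t=\partial_x(bg-\int Kg(z)\,dz+\nu g_x)$. For an appropriate primitive $G$ of $g$, integration by parts turns this into
\begin{equation}\label{7.1}
G_t=LG:=bG_x+\int k(x,z)\,(G(z)-G(x))\,dz+\nu G_{xx}.
\end{equation}
Note that \eqref{2.5} itself reads $f_t=Lf$. Let $\zeta(x):=(1+x^2)^{-1}$.

\begin{proposition}\label{P7.1}
Let $G$ solve \eqref{7.1} on $[0,T]$, and let $G/\ln(2+f)$, $G_x$, and all derivatives of $G_x$ be bounded. Then for $t\in[0,T]$,
\[
\int_\R\frac{\zeta(x)\,G(x,t)^2}{\sqrt{f(x,t)}}\,dx\le2\eta^{-C_*t}\int_\R\frac{\zeta(x)\,G(x,0)^2}{\sqrt{f(x,0)}}\,dx.
\]
\end{proposition}

The proof takes up the rest of this section. It uses two large constants $N$ and $A$. We choose $N$ first, then $A$, and then $\eps_M$, all depending only on $M$. Constants $C,c$ do not depend on them.

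\head{The energy.}
We write $\delta g:=g(z)-g(x)$ for any function $g$, and let
\[
r:=\frac sh,\qquad\Omega:=\sqrt f\,(1-Au^2),\qquad\Phi:=\frac{G^2}\Omega,\qquad v:=\sqrt\Phi.
\]
Regard $\Phi$ as a function of $(G,f,u)$, and let $\cB(x,z):=\delta\Phi-\Phi_G\,\delta G-\Phi_f\,\delta f-\Phi_u\,\delta u$, with the derivatives evaluated at $x$. Direct computation gives
\begin{align*}
\cB&=\Phi(z)-\frac{2G(x)G(z)}{\Omega(x)}+\Phi(x)\Big(\frac{1+r}2-\frac{2Au\,\delta u}{1-Au^2}\Big)\\
&=\Omega(z)\Big(\delta\frac G\Omega\Big)^2+\Phi(x)\Big(\frac{(\sqrt r-1)^2}2+\frac{A\sqrt r\,(\delta u)^2+2Au(\sqrt r-1)\,\delta u}{1-Au^2}\Big).
\end{align*}
The last parenthesis equals $(1+O(\sqrt A\,\eps))[\frac12(\sqrt r-1)^2+A(\delta u)^2]$. The first term on that line is at least $(v(z)-v(x)\sqrt{\Omega(z)/\Omega(x)})^2$, and $|\Omega(z)/\Omega(x)-1|\le2|\sqrt r-1|+CA\eps|\delta u|$. Therefore $\Phi$ is convex and
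\begin{equation}\label{7.2}
\cB\ge c\,(\delta v)^2+c\,\Phi(x)\big[(\sqrt r-1)^2+A(\delta u)^2\big].
\end{equation}
With $\Theta:=\frac12(r-100)_+$, the two formulas for $\cB$ also yield
\begin{equation}\label{7.3}
\Theta\,\Phi(x)\le\tfrac54\cB\qquad\text{and}\qquad|\cB-\Theta\,\Phi(x)|\le C\big(\Phi(x)+(1+r)\Phi(z)\big).
\end{equation}
With $\zeta$ always evaluated at $x$, define
\[
\cI:=\int\zeta\Phi\,dx,\qquad\bar k:=\frac1{y^2}\min\Big\{1,\frac{hs}{y^2}\Big\},\qquad\cE:=\iint_{|y|\le\lambda}\zeta\,\bar k\,\cB\,dzdx.
\]
We write $J\preceq J'$ when $J\le J'+C_*\cI$. We will use freely that $\zeta(x)$ and $\zeta(z)$ are comparable for $|y|\le2$, and that $\int_{|y|\ge\lambda}\zeta(x)y^{-2}dx\le C_*\zeta(z)$.

Let $\vartheta(a):=2a(1+a^2)^{-2}$. Differentiating \eqref{2.5} in $x$ at fixed $y$, using \eqref{1.1}, gives
\[
p_t-Lp=\mathcal R:=-\int\sum_\pm\frac{\vartheta(a_\pm)\,(p(x)\pm p(z))^2}{y^2}\,dz.
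\]
Since $G$ and $f$ solve \eqref{7.1}, $\Phi$ is convex, and $|\Phi_u|\le CA\eps\Phi$, we obtain
\[
\Phi_t-L\Phi\le-\int k\,\cB\,dz+CA\eps\,\Phi\,(|\mathcal R|+|Lp_0|).
\]
Antisymmetry of $K$ and $b+\int K\,dz=2b_-$ show that the adjoint of $L$ satisfies
\[
L^*\zeta=-2\zeta\,\partial_xb_--b\,\zeta'+\int k(z,x)\,\delta\zeta\,dz+\nu\zeta''.
\]
By Lemma \ref{L2.2}, for $|y|\le\eta^4$ each of $y(K_++K_-)$, $y^2k(x,z)$, and $y^2k(z,x)$ differs from $(1+p^2)^{-1}$ by at most $C_*\eta^{-2}|y|^{1/2}$. For larger $|y|$ we use $|K_\pm|\le|y|^{-1}$, \eqref{2.1}, and \eqref{2.4}. It follows that $|Lp_0|$ and $\zeta^{-1}|L^*\zeta+2\zeta\partial_xb_-|$ are at most $C_*|\ln\eta|$. Hence
\begin{equation}\label{7.4}
\cI'\le-I_1+2I_2+CA\eps I_3+C_*|\ln\eta|\,\cI,
\end{equation}
where
\[
I_1:=\iint\zeta\,k\,\cB\,dzdx,\qquad I_2:=-\int\zeta\Phi\,\partial_xb_-\,dx,\qquad I_3:=\int\zeta\Phi\,|\mathcal R|\,dx.
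\]

\head{Hardy-type bounds.}
With a small absolute constant $c_3$, fixed below, let
\[
\cP:=\{(x,z)\,|\,h\le|y|\le\lambda\},\qquad\cN:=\{(x,z)\,|\,h\le\lambda\eps^{-1},\ |y|\le\lambda,\ |p(z)y|\ge c_3s\}.
\]
By \eqref{4.2}, on $\cP$ we have $|p(z)|\le7\eps$ and $s\le2|y|$. On $\cN$ we have $h+s\le C\eps|y|$, so $\cN\subseteq\cP$.

\begin{lemma}\label{L7.2}
We have
\begin{gather}
\int\zeta\,\Phi\,\frac{p^2}f\,dx\preceq C\cE,\label{7.5}\\
\iint_\cP\zeta\,h\Phi(x)\frac{p(z)^2}{|y|^3}\,dzdx\preceq C\cE,\label{7.6}\\
\iint_\cN\zeta\,\big(h\Phi(x)+(h+s)\Phi(z)\big)\frac{|p(z)|}{|y|^3}\,dzdx\preceq C\eps\cE.\label{7.7}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{7.5} we only need to consider $h\le\lambda$. For $|y|\le h$ we then have $r\in[\frac12,2]$, $\bar k\ge\frac12y^{-2}$, $\delta p=\delta u$, and $(p-\Delta)^2\le h\int_{|y|\le h}(\delta u)^2y^{-2}dy$. Averaging $p^2\le2\Delta^2+2(p-\Delta)^2$ over $|y|\le h$ gives
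\[
\frac{p^2}h\le C\int_{|y|\le h}\frac{(\sqrt r-1)^2+(\delta u)^2}{y^2}\,dy,
\]
and \eqref{7.5} follows from \eqref{7.2}.

Next let $V:=\sqrt f\,v$. We claim that
\begin{equation}\label{7.8}
\iint_{\cP\cap\{V(x)>2V(z)\}}\zeta\,\frac{V(x)^2}{|y|^3}\,dzdx\le C\cE,
\end{equation}
and prove this by adapting a maximal function argument of H.-M. Nguyen \cite{Ngu}. Let
\[
e(x)^2:=h^{-3}\int_{|y|\le h/2}(\delta V)^2\,dz
\]
when $h\le2\lambda$, and $e(x):=0$ otherwise. In this integral $(\delta V)^2\le Ch\cB$ by \eqref{7.2}, so $\int\zeta e^2dx\le C\cE$. The same bound holds for the maximal function $e^*$ of $e$ over radii at most 1. The average $\bar V(x):=(\phi_{h/2}*V)(x)$ satisfies $|V-\bar V|\le Che$ and $|\bar V'|\le Ce$ when $h\le2\lambda$. The latter holds because the $x$-derivative of its kernel is $O(h^{-2})$ and has integral zero. On $\cP$ we therefore have
\[
|\delta V|\le C|y|\,e^*(x)+Cs\,e(z).
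\]
So if $V(x)>2V(z)$, then either $|y|\ge cV(x)/e^*(x)$ or $V(x)\le Cs\,e(z)$. In the first case, the integral of $V(x)^2|y|^{-3}$ in $z$ is at most $Ce^*(x)^2$. In the second, its integral in $x$ is at most $Ce(z)^2$ because $|y|\ge\frac s2$. This proves \eqref{7.8}.

Since $V(x)^2=h\Phi(x)$ and $|p(z)|\le7\eps$, \eqref{7.8} allows us to replace $h\Phi(x)$ by $4s\Phi(z)$ in \eqref{7.6} and \eqref{7.7}. We then integrate in $x$. In \eqref{7.6} we use $|y|\ge\frac s2$, and in \eqref{7.7} we use $h+s\le C\eps|y|$ and $|y|\ge c_3s/|p(z)|$. Both claims then follow from \eqref{7.5}.
\end{proof}

\head{Estimate on $I_1$.}
By \eqref{2.1}, \eqref{7.3}, and $r\le1+C|y|h^{-1}$, we have $|k|\cB\le Cy^{-2}(\Phi(x)+\Phi(z))$. So the region $|y|\ge\lambda$ contributes at most $C_*\cI$ in absolute value, and we now assume that $|y|\le\lambda$. We have $k=k_0+k_1$, where
\[
k_0:=\frac{\beta(a_-^2)-\beta(a_+^2)}{y^2},\qquad k_1:=p(z)\frac{\vartheta(a_+)+\vartheta(a_-)}{y^2},\qquad\beta(\tau):=\frac{1-\tau}{(1+\tau)^2}.
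\]
If $h>\lambda\eps^{-1}$, then $|a_+|\ge\eps^{-1}$ and \eqref{4.1} give $y^2k=(1+\Delta^2)^{-1}+O(\eps)$, so $k\ge c\bar k$.

Let now $h\le\lambda\eps^{-1}$. Since $|a_-|\le7\eps$, $a_+^2-a_-^2=4hsy^{-2}$, and $a_++a_-=2hy^{-1}$, we have
\[
k_0\ge c\bar k\qquad\text{and}\qquad|k_1|\le C|p(z)|\,y^{-2}\min\{1,h|y|^{-1}\}
\]
with absolute constants. We fix $c_3$ so that $|k_1|\le\frac16k_0$ outside $\cN$. Write $k_1\cB=k_1(\cB-\Theta\Phi(x))+k_1\Theta\Phi(x)$. By \eqref{7.3}, the first term is bounded by $\frac16k_0\cB$ outside $\cN$, and its contribution from $\cN$ is controlled by \eqref{7.7}.

In the second term we integrate by parts. Where $\Theta\ne0$ we have $h\le s\le C\eps|y|$, and so
\[
k_0=(1+O(\eps^2))\frac{12hs}{y^4}\qquad\text{and}\qquad k_1=\frac{4hp(z)}{y^3}+O(\eps^2)k_0.
\]
Since $p(z)\Theta=h\,\partial_z(\Theta^2)$ and $h\Theta\le\frac s2$, we obtain
\[
\int_{|y|\le\lambda}\frac{4hp(z)\Theta}{y^3}\,dz\ge-C_*-\int_{|y|\le\lambda}\frac{12h^2\Theta^2}{y^4}\,dz\ge-C_*-\Big(\frac12+C\eps^2\Big)\int_{|y|\le\lambda}k_0\Theta\,dz.
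\]
By \eqref{7.3}, this yields $\Phi(x)\int_{|y|\le\lambda}k_1\Theta\,dz\ge-C_*\Phi(x)-\frac23\int_{|y|\le\lambda}k_0\cB\,dz$. As $\frac16+\frac23<1$, we conclude that
\begin{equation}\label{7.9}
-I_1\preceq(-c+C\eps)\,\cE.
\end{equation}

\head{Estimate on $I_2$.}
Let $J:=K_--y^{-1}=-\Delta^2y^{-1}(1+\Delta^2)^{-1}$. Then
\[
-\partial_xb_-=-\int(\partial_x+\partial_z)J\,dz=-\int\frac{\vartheta(\Delta)\,\delta p}{y^2}\,dz.
\]
We split this integral using the symmetric set $\cO:=\{|y|\le\min\{\lambda,N(h+s)\}\}$. By \eqref{4.2}, on $\cO$ we have $r\in[\frac12,2]$ and $|y|\le4Nh$, and so $y^{-2}\le CN^2\bar k$. Moreover, each section $\cO_x:=\{z\,|\,(x,z)\in\cO\}$ is an interval whose endpoints satisfy $|y|\ge\min\{\lambda,Nh\}$.

The last integrand is antisymmetric in $(x,z)$. So the contribution of $\cO$ to $I_2$ is at most
\[
C\iint_\cO\frac{|\delta(\zeta\Phi)|\,|\delta p|}{y^2}\,dzdx\le C\iint_\cO\zeta\,\big(v(x)|\delta v|+(\delta v)^2+|y|\Phi(x)\big)\frac{|\delta p|}{y^2}\,dzdx.
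\]
By \eqref{7.2} and $|\delta p|\le\min\{15\eps,|\delta u|+C_*|y|\}$, this is $\preceq CN^2(A^{-1/2}+\eps)\cE$.

Outside $\cO_x$ we integrate $\partial_zJ$ exactly, and use the one-sided bound
\[
-\partial_xJ=\frac{2p\Delta-3\Delta^2-\Delta^4}{y^2(1+\Delta^2)^2}\le\frac{p^2}{y^2}.
\]
The result is at most $C_*$ when $Nh\ge\lambda$. Otherwise it is at most
\[
\frac{2p^2}{Nh}+\frac1{(Nh)^2}\int_{\cO_x}p(z)^2\,dz,
\]
because $|J|\le y^{-2}|\int_z^xp^2|$. We multiply this by $\zeta\Phi(x)$, integrate, and use $\Phi(x)\le2\Phi(z)+2(\delta v)^2$ in the second term. By \eqref{7.5} and \eqref{7.2}, the outcome is $\preceq C(N^{-1}+N^2\eps^2)\cE$. Thus
\begin{equation}\label{7.10}
I_2\preceq C\big(N^{-1}+N^2A^{-1/2}+N^2\eps\big)\,\cE.
\end{equation}

\head{Estimate on $I_3$.}
The region $|y|\ge\lambda$ contributes at most $C_*$ to $|\mathcal R|$. For $|y|\le\min\{h,\lambda\}$ we have $\bar k\ge\frac12y^{-2}$, and the integrand of $\mathcal R$ is bounded by $C(\delta p)^2y^{-2}+Cp^2h^{-2}$. So \eqref{7.2} and \eqref{7.5} apply there. On $\cP$ we have $|\vartheta(a_+)+\vartheta(a_-)|\le Ch|y|^{-1}$ and $|a_\pm|\le2h|y|^{-1}+|\Delta|$. Hence the integrand is bounded by
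\[
C\,\frac{p(x)^2}{y^2}+C\,\frac{h\,p(z)^2}{|y|^3}+C\,\frac{|\Delta\,p(x)\,p(z)|}{y^2}.
\]
The first two terms are controlled by \eqref{7.5} and \eqref{7.6}. They dominate the third when $r\le1$, since then $|\Delta|\le h|y|^{-1}$. When $r\ge1$, the third term is at most $C(p(x)^2+\Delta^2)y^{-2}$, and $\Delta^2y^{-2}\le C\bar k(\sqrt r-1)^2$. Therefore
\begin{equation}\label{7.11}
I_3\preceq C\cE.
\end{equation}

From \eqref{7.4} and \eqref{7.9}--\eqref{7.11} we get
\[
\cI'\le\big(-c+CN^{-1}+CN^2A^{-1/2}+C(N^2+A)\eps\big)\cE+C_*|\ln\eta|\,\cI.
\]
We choose $N$, $A$, and $\eps_M$ so that the coefficient of $\cE$ is negative and $1-Au^2\ge\frac12$. Gr\"onwall's inequality now proves Proposition \ref{P7.1}.

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{S8}

\noindent{\bf Existence of solutions.}
Choose $\cK$ containing $\psi$, let $T$ be from Proposition \ref{P4.1} with $\eps=\eps_M$, and let $f^\eta:=S^\eta_t(\phi_\eta*\psi+\eta)$. The functions $f^\eta_x(\cdot,t)$, with $t\in[0,T]$, have a common modulus of continuity that depends only on $\cK$. To see this, take any $\eps'\in(0,\eps_M]$ and the corresponding time $T'$ from Proposition \ref{P4.1}. For $t\le T'$ we use \eqref{4.1} with $\eps'$. For $t\ge T'$ we use Proposition \ref{P6.1} where $f^\eta$ is small, and Lemma \ref{L5.2} elsewhere.

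By this and \eqref{2.6}, along some sequence $\eta\to0$ the functions $f^\eta$ and $f^\eta_x$ converge locally uniformly on $\R\times[0,T]$. The limit $f\ge0$ satisfies $f-\psi\in C([0,T];BUC^1)$, and it solves \eqref{1.2} by the observation after \eqref{2.2}. It also inherits the bound from Lemma \ref{L5.2}. Hence the right-hand side of \eqref{1.1} is continuous and equals $\partial_xQ[f]$ on $\{f>0,\ t>0\}$, so \eqref{1.1} holds there pointwise.

\head{Uniqueness of solutions.}
Let $f$ be any solution on a compact time interval, with initial datum $\psi$, and choose $\cK$ containing all $f(\cdot,\tau)$. For small $\eta$ let $\psi_\tau:=\phi_\eta*f(\cdot,\tau)+\eta\in\cK_\eta$. Both $Q-Q^1$ and $\partial_xQ^1$ are continuous in the $C^1$ topology, so $\tau\mapsto\psi_\tau-\psi_0$ is a $C^1$ curve in $C^{1,1/2}$. It satisfies
\[
\partial_\tau\psi_\tau-\partial_xQ[\psi_\tau]-\nu\psi_\tau''=\partial_xG^\tau_0,\qquad G^\tau_0:=\phi_\eta*Q[f(\cdot,\tau)]-Q[\psi_\tau]-\nu\psi_\tau'.
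\]
Lemma \ref{L2.1} gives $|G^\tau_0|\le C_*\eta|\ln\eta|\ln(2+\psi_\tau)$. Since $\psi_\tau\ge\eta$, it follows that
\[
\int\zeta\,(G^\tau_0)^2\,\psi_\tau^{-1/2}\,dx\le C_*\eta^{3/2}|\ln\eta|^2.
\]

Let $g^\tau$ solve the linearization of \eqref{2.5} at the solution $S^\eta_t\psi_\tau$, with initial datum $\partial_xG^\tau_0$. Let
\[
G^\tau(\cdot,t):=G^\tau_0+\int_0^t\Big(bg^\tau-\int Kg^\tau(z)\,dz+\nu g^\tau_x\Big)dt'.
\]
Then $G^\tau_x=g^\tau$, and $G^\tau$ satisfies the hypotheses of Proposition \ref{P7.1} by \eqref{2.1}. For $\tau\le t\le T$, the chain rule and the semigroup property give $\frac d{d\tau}S^\eta_{t-\tau}\psi_\tau=g^\tau(\cdot,t-\tau)$. Therefore
\[
\psi_t-S^\eta_t\psi_0=\partial_x\int_0^tG^\tau(\cdot,t-\tau)\,d\tau.
\]
By Proposition \ref{P7.1}, the squared $L^2$ norm of the last integral on any bounded interval is at most an $\eta$-independent multiple of $\eta^{3/2-C_*t}|\ln\eta|^2$. So for $t\le\min\{T,C_*^{-1}\}$ we have
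\[
f(\cdot,t)=\lim_{\eta\to0}S^\eta_t(\phi_\eta*\psi+\eta)
\]
in the sense of distributions. The right-hand side depends only on $\psi$, and the length of this time interval depends only on $\cK$. Uniqueness follows by iteration.

\head{The remaining claims.}
We can now continue $f$ to a maximal interval $[0,T_\psi)$, and (i) follows by covering $[0,T]$ with finitely many overlapping intervals of local existence. The lower bound in (ii) is the time from Proposition \ref{P4.1}. If $T_\psi<\infty$ and $|f_x|\le M$, then $[f]$ is bounded by \eqref{2.6}. Applying this lower bound at times close to $T_\psi$ gives the second claim in (ii).

In (iii), all $\psi_n$ and $\psi$ belong to a single $\cK$. So on $\R\times[0,T]$ the functions $f_n-\psi_n$ and their $x$-derivatives are uniformly bounded and equicontinuous. Each subsequential limit of $f_n$ is a solution with initial datum $\psi$, and hence equals $f$. If $\psi$ is bounded and $x_n\in\R$ are arbitrary, then along a subsequence $f_n(x_n+\cdot,\cdot)$ and $f(x_n+\cdot,\cdot)$ converge in the same sense to two solutions with the same initial datum. These coincide, so the convergence is uniform. This finishes the proof of Theorem \ref{T1}.

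Finally, let $\psi$ be as in Theorem \ref{T2}. Lemmas \ref{L2.2} and \ref{L5.3} yield $c_M>0$ such that all $f^\eta$ exist on $[0,c_M\mu^{-1}]$ and satisfy $|f^\eta_x|\le M+1$ and $|f^\eta_{xx}|\le2\mu$ there. Their limit is a solution on this interval with the same bounds, which proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}}\label{S9}

Let $\alpha\in(0,1)$ and $\gamma:=\min\{1,\frac32\alpha\}\in(\alpha,2\alpha)$. Assume that $0\le f\in L^\infty([0,T];C^{1,\alpha})$ solves \eqref{1.2} with initial datum $\psi$. By \eqref{2.6}, it is the solution from Theorem \ref{T1}. In this section, constants may depend on $\alpha$, $T$, and $f$.

\head{The flux near a contact point.}
Let $j(y,\tau):=\kappa(y,\tau)-y^{-1}=-\tau^2y^{-1}(y^2+\tau^2)^{-1}$ and $\mathcal A(a):=a-\arctan a$. At a zero $\xi$ of $f(\cdot,t)$ define
\[
U(\xi,t):=2\int_\R j(\xi-z,f(z,t))\,dz.
\]
Translate so that $\xi=0$, and let $|x|\le r\le\frac12$. We claim that
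\begin{gather}
|Q[f](x)-Uh|\le Cr^\alpha h,\label{9.1}\\
Q[f](x)-Uh=-\int_{z>0,\,|y|\le2r}\mathcal A(a_+)\,dz+O(r^\gamma h+r^{1+3\alpha})\qquad\text{if }x>0.\label{9.2}
\end{gather}

The part of $Q[f](x)$ with $|y|\ge2r$ is $\int_{|y|\ge2r}\int_{-h}^hj(y,s+\tau)\,d\tau dz$. We have $|\partial_yj|\le C\tau^2y^{-4}$, $|\partial_\tau j|\le2|\tau||y|^{-3}$, and $f(z)\le C\min\{|z|^{1+\alpha},|z|\}$. So in this region
\[
|j(y,s+\tau)-j(-z,s)|\le Cr\min\{|y|^{2\alpha-2},y^{-2}\}.
\]
Since also $\int_{|z|\le3r}|j(-z,s)|\,dz\le Cr^{2\alpha}$, this part equals $Uh+O(r^\gamma h)$.

For $|y|\le2r$ we have $|s-h|\le Cr^\alpha|y|$, and $f\ge0$ also gives $|s-h|\le h+C|y|^{1+\alpha}$. The inside integral in \eqref{2.2} is therefore bounded by both $Cr^\alpha$ and $Cr^\alpha h(h+|y|^{1+\alpha})y^{-2}$. Using these for $|y|\le h$ and $|y|\ge h$, respectively, yields \eqref{9.1}. The same bounds with $r=\frac12$ do not require $f(0)=0$, and they show that $|Q[f]|\le Cf$ on $\R$. To get \eqref{9.2}, write the part with $|y|\le2r$ as $-\int_{|y|\le2r}\sum_\pm\mathcal A(a_\pm)\,dz$. Then use $|\mathcal A(a)|\le|a|^3$, $|a_-|\le Cr^\alpha$, and $|a_+|\le Cr^\alpha$ when $z\le0<x$.

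\begin{lemma}\label{L9.1}
Assume that $f(\xi(t),t)=0$ and $\xi'(t)=-U(\xi(t),t)$ on $[0,T]$, with $\xi(0)=0$. Then $\int_0^r(r-x)^2\psi(x)\,dx\le Cr^{4+\gamma}$ for all small $r>0$.
\end{lemma}

\begin{proof}
In the frame moving with $\xi$ we have $f_t=\partial_x(Q[f]-Uf)$, and this flux vanishes at $x=0$. So $I(t):=\int_0^r(r-x)^2f\,dx$ satisfies $I'=2\int_0^r(r-x)(Q[f]-Uf)\,dx$. Since $\mathcal A(a_+)$ is antisymmetric in $(x,z)$, the integral in \eqref{9.2} contributes
\[
\iint_{x,z>0,\,|y|\le2r}\big[(r-z)_+-(r-x)_+\big]\mathcal A(a_+)\,dzdx\ge\iint_{[0,r]^2}|y|\,\mathcal A\Big(\frac h{|y|}\Big)dzdx\ge c\int_0^rf^2\,dx
\]
to $I'$. Here we used that both factors in the first integrand have the sign of $y$, and that $h\le\frac r2$. The error terms contribute at most $Cr^{1+\gamma}\int_0^rf\,dx+Cr^{3+3\alpha}\le\frac c2\int_0^rf^2dx+Cr^{3+2\gamma}$ in absolute value. By the Cauchy--Schwarz inequality,
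\[
I'\ge cr^{-5}I^2-Cr^{3+2\gamma}.
\]
If $I(0)$ exceeds a large multiple of $r^{4+\gamma}$, then $I'\ge\frac c2r^{-5}I^2$ on $[0,T]$. As $I$ stays finite, this forces $I(0)\le Cr^5\le Cr^{4+\gamma}$.
\end{proof}

\noindent{\bf The spaces $C^{1,\alpha}$ and $H^\sigma$ with $\sigma<\frac52$.}
Let $\beta\in(1+\alpha,1+\gamma)$. Let $\psi\ge0$ be compactly supported in $[0,\infty)$, smooth on $(0,\infty)$, and equal to a positive multiple of $x_+^\beta$ near 0. Then $\psi\in H^{3/2+\alpha}\subseteq C^{1,\alpha}$, and its norm can be arbitrarily small. The conclusion of Lemma \ref{L9.1} fails for $\psi$, so to reach a contradiction we only need to find the curve $\xi$.

The function $F(x,t):=\int_{-\infty}^x\psi+\int_0^tQ[f(\cdot,t')](x)\,dt'$ is $C^1$, with $F_x=f$ and $|F_t|\le CF_x$. So $F$ is non-decreasing along lines $x'=C$ and non-increasing along lines $x'=-C$. It follows that $F\ge0$ and $\{F(\cdot,t)=0\}=(-\infty,\xi(t)]$ for a Lipschitz function $\xi$ with $\xi(0)=0$. Clearly $f(\xi(t),t)=0$, and $U(\xi(t),t)$ is continuous. By \eqref{9.1}, within distance $r$ of $\xi(t)$ the same monotonicity holds along the curves $x'=-U(\xi(t),t)\pm Cr^\alpha$. Taking $r\to0$ gives $\xi'=-U$, as required.

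\head{The space $H^{5/2}$.}
Let $\psi\ge0$ be even, compactly supported, smooth away from 0, and equal to a positive multiple of $x^2\ln\ln|x|^{-1}$ near 0. Then $\psi\in H^{5/2}$ because $\psi''$ is the trace of a radial function from $H^1(\R^2)$. Assume that $f\in L^\infty([0,T];H^{5/2})$. Then $f$ is even by uniqueness, and $f_x$ is log-Lipschitz. So at $x=0$ we have $|p(z)|\le C|y|\ln\frac2{|y|}$ and $s\le h+C|y|^{3/2}$ for $|y|\le1$. Since $|K|\le\min\{|y|^{-1},4hs|y|^{-3}\}$, whenever $h(t):=f(0,t)\in(0,1]$ we get from \eqref{1.1} that
\[
h'=-\int Kp(z)\,dz\le Ch\ln\frac2h.
\]
Osgood's lemma and $h(0)=0$ now give $h\equiv0$. Also $U(0,t)=0$ by symmetry, so Lemma \ref{L9.1} applies with $\xi\equiv0$, $\alpha=\frac34$, and $\gamma=1$. This contradicts $\lim_{x\to0}x^{-2}\psi(x)=\infty$ and finishes the proof of Theorem \ref{T3}.

\end{document}
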